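\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{NN}[thm]{}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\C}{\mathbb C}
\newcommand{\MM}{\mathbb M}
\newcommand{\K}{\mathcal K}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Her}{\operatorname{Her}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\CA}{$C^*$-algebra}

\title{A Voiculescu--Weyl--von Neumann theorem without the UCT}
\author{Claude}
\date{Autonomous unpublished manuscript}

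\begin{document}
\maketitle

\begin{abstract}
Let $A$ be any unital separable amenable \CA. Let $B$ be a non-unital separable simple \CA\ with continuous scale and strict comparison, which has a tracial state and whose $2$-quasitraces are traces. We show that two unital essential homomorphisms $\phi,\psi:A\to M(B)$ agree on traces if and only if there is a continuous path of unitaries $u_t\in M(B)$ such that $u_t\phi(a)u_t^*-\psi(a)$ lies in $B$ and tends to zero for every $a\in A$. Every continuous affine map from $T(B)$ to the faithful tracial states of $A$ comes from such a homomorphism. No UCT is assumed, and $B$ need not be amenable, $\mathcal Z$-stable or of real rank zero.

The same proof shows that homomorphisms from a separable amenable \CA\ into a II$_1$ factor are determined by their trace up to asymptotic unitary equivalence in norm.
\end{abstract}

\section{Introduction}

In Brown--Douglas--Fillmore theory, the uniqueness of the trivial extension rests on Voiculescu's theorem \cite{Voi}: two faithful unital essential representations of a separable \CA\ on a separable Hilbert space are unitarily equivalent up to a small compact perturbation. Suppose that $\K$ is replaced by a non-unital simple \CA\ $B$ with continuous scale. The corona algebra is still purely infinite and simple, and Gabe, Lin and Ng \cite{GLN} classified the essential extensions of a separable amenable \CA\ $A$ by $B$ in terms of $KK(A,M(B)/B)$. But if $B$ has traces, then so does $M(B)$, and they distinguish homomorphisms $A\to M(B)$.

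It is proved in \cite[Theorem 10.8, Corollary 11.10]{GLN} that traces are the only obstruction, under two restrictions. The algebra $B$ has tracial rank zero, and $A$ belongs to a class $\mathcal A_0$ of inductive limits of UCT algebras, which contains the unital AH-algebras with a faithful trace and the finite classifiable simple algebras. We remove the restriction on $A$ and weaken the one on $B$ to strict comparison.

Throughout, we say that $B$ satisfies {\bf (S)} if it is a non-unital separable simple \CA\ with continuous scale and strict comparison, $T(B)\ne\emptyset$, and all its $2$-quasitraces are traces. The last condition is automatic if $B$ is exact or has tracial rank zero. A homomorphism into $M(B)$ is \emph{essential} if its composition with the quotient map $\pi:M(B)\to M(B)/B$ is injective.

\begin{thmintro}\label{A}
Let $A$ be a unital separable amenable \CA, let $B$ satisfy {\rm (S)}, and let $\phi,\psi:A\to M(B)$ be unital essential homomorphisms. The following are equivalent.
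\begin{enumerate}
\item[(1)] $\tau\circ\phi=\tau\circ\psi$ for all $\tau\in T(B)$.
\item[(2)] There is a norm continuous path of unitaries $(u_t)_{t\ge0}$ in $M(B)$ such that, for all $a\in A$,
$$u_t\phi(a)u_t^*-\psi(a)\in B\ \text{ for all } t,\qquad \lim_{t\to\infty}\|u_t\phi(a)u_t^*-\psi(a)\|=0.$$
\end{enumerate}
\end{thmintro}

The range of the invariant is as large as possible. Write $T_f(A)$ for the set of faithful tracial states of $A$.

\begin{thmintro}\label{B}
For $A$ and $B$ as above, $\phi\mapsto(\tau\mapsto\tau\circ\phi)$ is a bijection from the unital essential homomorphisms $A\to M(B)$, modulo the relation {\rm (2)}, onto the continuous affine maps $T(B)\to T_f(A)$.
\end{thmintro}

The closest later result known to us is due to Hua and White \cite{HW}. They show that unital embeddings of a separable amenable \CA\ \emph{satisfying the UCT} into a II$_1$ factor are approximately unitarily equivalent in norm when they have the same trace. Our proof of Theorem \ref{A} also removes the UCT from that statement, and gives a path of unitaries.

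\begin{thmintro}\label{C}
Let $A$ be a separable amenable \CA\ and $(M,\tau)$ a {\rm II}$_1$ factor. Two homomorphisms $\phi,\psi:A\to M$ satisfy $\tau\circ\phi=\tau\circ\psi$ if and only if there is a norm continuous path of unitaries $u_t\in M$ with $\|u_t\phi(a)u_t^*-\psi(a)\|\to0$ for all $a\in A$.
\end{thmintro}

Following Schafhauser \cite{Sch}, the approach of \cite{HW} and \cite{CGSTW} first matches two maps in trace norm. This leaves a $KK$-obstruction, which is computed with the UCT. We cancel the obstruction instead. We join the trace norm intertwiners by a path which moves more and more slowly in operator norm, and along which the errors are summable in trace norm. In $M(B)$, as in a II$_1$ factor, infinitely many pieces of summable size fit into a small corner. An Eilenberg swindle along the path can therefore be carried out inside the algebra. This is the main new point.

The other techniques have known origins. Section 3 adapts Haagerup's construction of intertwiners \cite{Haa}. Scalar compressions, and clipped sums of centered symmetries with bounded fourth moment, were used to obtain uniform property $\Gamma$ in the solution of the Toms--Winter conjecture in \cite{OAI}; see \cite{EHSSTW} for a solution by local quantization. We need a version for two maps into a non-amenable algebra, and prove it in full. The shift in Section 5 is an infinite form of the stable uniqueness arguments of \cite{Lin02,DE}. Absorption by excision goes back to Kirchberg and to Matui and Sato \cite{MS}. We do not treat algebras without continuous scale, or quasitraces which are not traces.

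This article is organized as follows.

Section 2: We fix notation and collect properties of $M(B)$ and its tracial ultrapower.

Section 3: We prove uniqueness in trace norm and construct the slow path.

Section 4: We show that an essential homomorphism absorbs pieces of small total rank.

Section 5: We prove Theorems \ref{A} and \ref{C}.

Section 6: We construct homomorphisms with prescribed traces and prove Theorem \ref{B}.

\section{Preliminaries}

\begin{df}
Homomorphisms are $*$-homomorphisms, $\Ad u(x)=uxu^*$, and $\Her(b)$ is the hereditary subalgebra generated by $b$. For a trace $\tau$, put $\|x\|_{2,\tau}=\tau(x^*x)^{1/2}$ and $d_\tau(b)=\lim_n\tau(b^{1/n})$. Under (S), \emph{strict comparison} means that $a\lesssim b$ whenever $a,b\in(B\otimes\K)_+$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(B)$. For continuous scale see \cite[Definition 3.4]{GLN}.
\end{df}

\begin{NN}
We treat two cases together.

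\emph{Case} (I): $M=M(B)$, where $B$ satisfies (S), and $X=T(B)$.

\emph{Case} (II): $M$ is a II$_1$ factor and $X$ consists of its trace.

In Case (I), $C(B)=M/B$ is purely infinite and simple, and $X$ is a compact metrizable simplex \cite[3.5, 5.4, 6.5]{GLN}. Each $\tau\in X$ extends to a faithful trace on $M$. Put $\|x\|_2=\sup_{\tau\in X}\|x\|_{2,\tau}$. By Dini's theorem, $\|1-e_n\|_2\to0$ for an increasing approximate identity $(e_n)$ of $B$. Hence $\tau\mapsto\tau(x)$ is continuous on $X$ for $x\in M$, and the unit ball of $B$ is $\|\cdot\|_2$-dense in that of $M$.

In Case (II), all conditions involving $B$ or $\pi$ are to be ignored.
\end{NN}

The next lemma rests on a recent discovery of Thiel \cite{Th} and of \cite{OAI}. We include the argument, which uses the integer spectral cuts of \cite{OAI}, because our algebras are not unital.

\begin{lem}
If $B$ satisfies {\rm (S)}, then $B$ has stable rank one and tracial approximate oscillation zero.
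\end{lem}

\begin{proof}
By Lin's theorem (\cite{Linsr}, quoted as \cite[Theorem 5.2]{GLN}), it suffices to show that ${\rm Cu}(B)$ is almost divisible. Let $x\in(B\otimes\K)_+$, $0<\ep<\|x\|$ and $k\ge1$. Put $a=f(x)$, where $0\le f\le1$ is continuous, vanishes near $0$ and equals $1$ on $[\ep,\infty)$. Then $d_\tau((x-\ep)_+)\le\tau(a)\le d_\tau(x)$ and $\inf_X\tau(a)>0$.

Given $\dt>0$, Glimm's lemma gives a non-zero $e\in B_+$ with $d_\tau(e)<\dt$ on $X$. Since $a$ is in the Pedersen ideal, it is a finite sum $\sum y_i^*y_i$ with $y_iy_i^*\in\Her(e)$. Put $b=(k+\frac12)^{-1}\sum y_iy_i^*$ and $z=\bigoplus_{j\ge0}(b-j)_+$, a finite direct sum. Then $d_\tau(z)$ is the integral of $\lceil t\rceil$ against the spectral measure of $b$. As $d_\tau(b)<\dt$,
$$\tau(a)/(k+\tfrac12)\le d_\tau(z)\le\tau(a)/(k+\tfrac12)+\dt .$$
For small $\dt$, strict comparison gives $k[z]\le[x]$ and $[(x-\ep)_+]\le(k+1)[z]$.
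\end{proof}

\begin{NN}
The following known results therefore apply in Case (I). Their analogues in Case (II) are elementary.
\begin{enumerate}
\item[(F1)] Projections in $M(B\otimes\K)\setminus B\otimes\K$ which agree on $X$ are equivalent. Every continuous affine function $X\to(0,1)$ is the trace of a projection in $M\setminus B$ \cite[Theorem 5.5, Corollary 5.6]{GLN}.
\item[(F2)] If $a,b\in M_+$, $b\notin B$ and $d_\tau(a)<d_\tau(b)$ on $X$, then $a\lesssim b$ \cite[Theorem 6.6]{KNZ}.
\item[(F3)] $\ell^\infty(B)/\{(x_n):\|x_n\|_2\to0\}$ has real rank zero (\cite[Theorem 6.4]{FL}; see also \cite{Fu}).
\end{enumerate}
\end{NN}

Fix a free ultrafilter $\omega$ and put $N=\ell^\infty(M)/\{(x_n):\lim_\omega\|x_n\|_2=0\}$. A \emph{limit trace} on $N$ is one of the form $(x_n)\mapsto\lim_\omega\tau_n(x_n)$ with $\tau_n\in X$.

\begin{lem}\label{LN}
{\rm (1)} $N$ has real rank zero.

{\rm (2)} If $x=(x_n)\in N$ is self-adjoint, then $\max_{\tau\in T(N)}\tau(x)=\lim_\omega\max_{\tau\in X}\tau(x_n)$.

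{\rm (3)} For each projection $p\in N$ and $\ep>0$ there is a projection $p'\le p$ with $|\tau(2p'-p)|<\ep$ for all $\tau\in T(N)$.
\end{lem}

\begin{proof}
In Case (II), $N$ is a II$_1$ factor. In Case (I), (1) follows from (F3).

We claim that projections $P,Q\in M_r(N)$ satisfy $P\lesssim Q$ if $\tau(Q-P)$ is bounded below by a positive constant on limit traces. Lift them to positive contractions $P_n,Q_n\in M_r(B)$ and put $g(t)=\min(2t,1)$. For $\omega$-most $n$ and all $\tau\in X$,
$$d_\tau((P_n-\tfrac12)_+)\le\tau(g(P_n))<2\tau((Q_n-\tfrac12)_+)\le d_\tau((Q_n-\tfrac12)_+).$$
Strict comparison gives $y_n$ with $y_n^*y_n=(P_n-\frac34)_+$ and $g(Q_n)y_n=y_n$. Then $y=(y_n)$ satisfies $4y^*y=P$ and $Qy=y$, which proves the claim.

For (2), let $c$ be the right-hand side, which is the maximum over limit traces. By (1) we may assume $x=\sum(m_i/m)p_i$, with projections $p_i$, integers $m_i\ge0$, and $m$ as large as we wish. By the claim, $\bigoplus p_i^{\oplus m_i}$ is subequivalent to $\lfloor mc\rfloor+2$ copies of $1$. So $\tau(x)\le c+2/m$ for every $\tau\in T(N)$.

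For (3), let $\dt>0$ be small. Applying (F1) in each coordinate gives projections $e,e'\in N$ with $\tau(e)=\tau(p)/2+\dt$ and $\tau(e')=2\dt$ for all limit traces, hence for all traces. By the claim, $e\lesssim p\oplus e'$. Riesz decomposition \cite{Zh} splits $e$ into a part equivalent to some $p'\le p$ and a part subequivalent to $e'$. Then $|\tau(p')-\tau(p)/2|\le\dt$.
\end{proof}

By (2), $\|x\|_2:=\sup_{T(N)}\|x\|_{2,\tau}=\lim_\omega\|x_n\|_2$ is a norm on $N$, and Kirchberg's $\ep$-test \cite[Lemma 3.1]{KR} applies to conditions imposed uniformly on $T(N)$. That is, countably many such closed conditions on an element of a fixed ball can be met exactly if any finitely many can be met approximately. We also use the standard inequality
\begin{equation}\label{lip}
\|[f(h),x]\|_{2,\tau}\le\|[h,x]\|_{2,\tau}\qquad(h=h^*,\ f\text{ is $1$-Lipschitz}).
\end{equation}

\section{Maps to the tracial ultrapower}

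In this section $A$ is a unital separable amenable \CA.

\begin{lem}\label{phase}
Let $D\subset N$ be a finite dimensional $C^*$-subalgebra containing $1$, let $G\subset N$ be finite, and let $\ep>0$. There is a self-adjoint unitary $z\in D'\cap N$ with $|\tau(zy)|<\ep$ for all $y\in G$ and $\tau\in T(N)$.
\end{lem}

\begin{proof}
Let $e^j_{kl}$ be matrix units for $D$. If $z_j\in e^j_{11}Ne^j_{11}$ are self-adjoint unitaries, then $z=\sum_{j,k}e^j_{k1}z_je^j_{1k}$ is a self-adjoint unitary in $D'$, and $\tau(zy)=\sum_j\tau(z_j\sum_ke^j_{1k}ye^j_{k1})$. So it suffices to find a suitable self-adjoint unitary in a given corner $pNp$.

Use real rank zero successively for the real and imaginary parts of the elements of $G$. This gives a partition $p=\sum p_k$ into projections, and scalars $\alpha_k(y)$, with $\|p_kyp_k-\alpha_k(y)p_k\|<\ep/2$. Choose $p_k'\le p_k$ by Lemma \ref{LN}(3) and put $z=\sum(2p_k'-p_k)$. Then $|\tau(zy)|\le\ep/2+\sum_k|\alpha_k(y)|\,|\tau(2p_k'-p_k)|$, and the last sum can be made uniformly small.
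\end{proof}

\begin{lem}\label{clip}
Let $\phi,\psi:A\to N$ be unital homomorphisms which agree on $T(N)$. Let $G\subset N$ be a finite set of contractions and $R\ge1$. There is $w\in N$ with $\|w\|\le R$ and $w\phi(a)=\psi(a)w$ for all $a\in A$, such that
$$|\tau(wy)|\le12R^{-3},\qquad|\tau((w^*w-1)y)|\le12R^{-2}\qquad(y\in G,\ \tau\in T(N)).$$
If $\phi=\psi$, then $w$ may be taken self-adjoint.
\end{lem}

\begin{proof}
Fix a finite set $F=F^*\subset A$ and $\ep>0$. Given a unitary $u\in N$, a finite dimensional $D\subset N$ containing $1$, and elements $d_a\in D$, define a continuous affine function on $T(N)$ by
$$c(\tau)=\sum_{a\in F}\big(2\|u\phi(a)-\psi(a)u\|_{2,\tau}^2+8\|\psi(a)-d_a\|_{2,\tau}^2\big).$$
Every unitary $z\in D'\cap N$ satisfies
\begin{equation}\label{cost}
\sum_{a\in F}\|zu\phi(a)-\psi(a)zu\|_{2,\tau}^2\le c(\tau).
\end{equation}

For each single $\tau$ we can arrange $c(\tau)<\ep$. Indeed, put $\mathcal N=\pi_\tau(N)''$ and $\mathcal P=\pi_\tau\psi(A)''$. The map $\pi_\tau\psi(a)\mapsto\pi_\tau\phi(a)$ extends to a normal embedding $\beta:\mathcal P\to\mathcal N$ which preserves every normal trace of $\mathcal N$. By Connes' theorem \cite{Con}, $\pi_\tau\psi(F)$ is approximated in $\|\cdot\|_{2,\tau}$ by a finite dimensional $D_0\subset\mathcal P$. On $D_0$ the map $\beta$ is implemented by a unitary of $\mathcal N$, and Kaplansky's density theorem gives $u$. If $\phi=\psi$, take $u=1$. Next, $\ell^\infty(N)$ has real rank zero and maps onto the tracial ultrapower of $\mathcal N$, and matrix units lift along surjections from real rank zero algebras. So there are homomorphisms $D_0\to N$ which approximate the inclusion $D_0\subset\mathcal N$ in $\|\cdot\|_{2,\tau}$. Adjoining $1$ to the range of one of them gives $D$.

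By compactness of $T(N)$ and the Hahn--Banach theorem, there are finitely many choices $(u_j,D_j,c_j)$ and convex coefficients $\lambda_j$ with $\sum\lambda_jc_j<\ep$ on all of $T(N)$. Put
$$w_0=\sum_j\lambda_j^{1/2}z_ju_j,$$
where the $z_j\in D_j'\cap N$ are chosen successively by Lemma \ref{phase}. A word which contains $z_j$ once and no later $z_i$ has trace $\tau(z_jy)$, where $y$ is known before $z_j$ is chosen. So any prescribed finite family of such traces can be made uniformly as small as we wish. With \eqref{cost} this gives, for all $\tau\in T(N)$ and $y\in G$,
$$\sum_{a\in F}\|w_0\phi(a)-\psi(a)w_0\|_{2,\tau}^2<2\ep,\qquad|\tau(w_0y)|<\ep,\qquad|\tau((w_0^*w_0-1)y)|<\ep.$$
We can also arrange $\tau(|w_0|^4)\le12$. To see this, let $S$ be the sum of the first $j-1$ terms and $v$ the $j$-th. As above, we may assume $\|S\|_2^2\le1.01$. In the expansion of $\tau(|S+v|^4)-\tau(|S|^4)$, the four terms of degree one in $v$ can be made arbitrarily small. Each of the other eleven is at most $1.01\lambda_j$ in modulus, by H\"older's inequality. Now sum over $j$.

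Put $w=w_0g(|w_0|)$, where $g(t)=\min(1,R/t)$. Then $\|w\|\le R$, and the fourth moment bound gives
$$\tau(|w_0-w|)\le12R^{-3},\qquad\tau(|w_0^*w_0-w^*w|)\le12R^{-2}.$$
The matrix $\left(\begin{smallmatrix}0&w^*\\w&0\end{smallmatrix}\right)$ is obtained from $\left(\begin{smallmatrix}0&w_0^*\\w_0&0\end{smallmatrix}\right)$ by the $1$-Lipschitz function $tg(|t|)$. By \eqref{lip} with $x=\phi(a)\oplus\psi(a)$, the bound $2\ep$ on the intertwining error persists for $w$. The $\ep$-test finishes the proof.
\end{proof}

\begin{thm}\label{trace}
Let $\phi,\psi:A\to N$ be unital homomorphisms which agree on $T(N)$, and let $G\subset N$ be countable. There is a unitary $u\in N$ with $\Ad u\circ\phi=\psi$ and $\tau(uy)=0$ for all $y\in G$ and $\tau\in T(N)$. If $\phi=\psi$, then $u$ may be taken self-adjoint.
\end{thm}

\begin{proof}
By the $\ep$-test we may take $G$ to be a finite set of contractions. Fix an integer $R>36$. Starting from $v_0=0$, we define contractions $v_n$ with $v_n\phi(a)=\psi(a)v_n$.

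Given $v=v_n$, put $h=1-|v|$ and $k=1-|v^*|$. These commute with $\phi(A)$ and $\psi(A)$ respectively, and $\tau(\phi(a)(v^*v)^m)=\tau(\psi(a)(vv^*)^m)$ for all $m\ge0$. So $(\phi,h)$ and $(\psi,k)$ define homomorphisms $A\otimes C[0,1]\to N$ which agree on traces. Apply Lemma \ref{clip} to them, with the finite set $hG\cup\{hv^*,h^2\}$. The resulting $w$ satisfies $wh=kw$. Put
$$v_{n+1}=v+R^{-1}wh=v+k^{1/2}(w/R)h^{1/2}.$$
This is an intertwiner, and it is self-adjoint if $v$ and $w$ are. It is a contraction: for unit vectors $\xi,\eta$ in any representation,
$$|\langle v_{n+1}\xi,\eta\rangle|\le\langle|v|\xi,\xi\rangle^{1/2}\langle|v^*|\eta,\eta\rangle^{1/2}+\langle h\xi,\xi\rangle^{1/2}\langle k\eta,\eta\rangle^{1/2}\le1.$$

Fix $\tau$ and put $\dt_n=\tau(1-v_n^*v_n)$. Since $h\ge(1-v^*v)/2$, we have $\tau(h^2)\ge\dt_n^2/4$. Hence
$$\dt_{n+1}\le\dt_n-\frac{\dt_n^2}{4R^2}+\frac{36}{R^4},\qquad|\tau((v_{n+1}-v_n)y)|\le\frac{12}{R^4}\quad(y\in G).$$
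If $\dt_n\ge3R^{-1/2}$ for all $n<R^3$, then $\dt_{R^3}\le1-\frac94+\frac{36}R<0$, which is absurd. Therefore $\dt_{R^3}\le3R^{-1/2}+36/R$, while $|\tau(v_{R^3}y)|\le12/R$. These bounds do not depend on $\tau$. The $\ep$-test gives an intertwining contraction $u$ with $\tau(uy)=0$ and $\tau(1-u^*u)=\tau(1-uu^*)=0$ for all $\tau$. It is a unitary.
\end{proof}

\begin{cor}\label{log}
Let $\psi:A\to N$ be a unital homomorphism. Every unitary $w\in\psi(A)'\cap N$ equals $e^{iH}$ for a self-adjoint $H\in\psi(A)'\cap N$ with $\|H\|\le2\pi$ and $\|H\|_2^2\le25\|w-1\|_2$.
\end{cor}

\begin{proof}
Put $D_0=C^*(\psi(A),w)$. Theorem \ref{trace} gives, successively, self-adjoint unitaries $s_j\in D_{j-1}'\cap N$ with $\tau(s_jD_{j-1})=0$ for all $\tau$, where $D_j=C^*(D_{j-1},s_j)$. All these algebras are amenable. Under every trace, $\xi=\sum_{j=1}^m\pi2^{-j}s_j$ is independent of $w$ and is uniformly distributed on $2^m$ points of $(-\pi,\pi)$ with spacing $2\pi2^{-m}$.

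Choose a continuous $g:\mathbb T\to[-\pi,\pi]$ with $g(e^{i\alpha})=\alpha$ for $|\alpha|\le\pi-2^{-m}$, and put $H=\xi+g(e^{-i\xi}w)$. Regard $w=e^{i\theta}$, $|\theta|\le\pi$, and $\xi$ as random variables. Then $e^{iH}=w$ outside an event of probability at most $2^{-m}$. Also $H=\theta$ unless $|\xi|>\pi-|\theta|-2^{-m}$, and for given $\theta$ this has probability at most $|\theta|/\pi+O(2^{-m})$. Thus, uniformly in $\tau$,
$$\tau(H^2)\le\tau(\theta^2+4\pi|\theta|)+O(2^{-m})\le25\,\tau(|w-1|)+O(2^{-m}).$$
Apply the $\ep$-test.
\end{proof}

\begin{prop}\label{path}
Let $\phi,\psi:A\to M$ be unital homomorphisms which agree on $X$. There is a Lipschitz path of unitaries $(u_t)_{t\ge0}$ in $M$, lying in $1+B$ in Case {\rm (I)}, such that $\phi_t=\Ad u_t\circ\phi$ satisfies
$$\lim_{t\to\infty}\|u_{t+1}-u_t\|=0,\qquad\lim_{t\to\infty}\sum_{k\ge0}\|\phi_{t+k}(a)-\psi(a)\|_2^2=0$$
for all $a$ in a dense subset of $A_{s.a.}$.
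\end{prop}

\begin{proof}
Let $F_n\subset A_{s.a.}$ be increasing finite sets with dense union. Let $\mathcal U$ be the group generated by the $e^{ih}$, where $h\in B_{s.a.}$ in Case (I) and $h\in M_{s.a.}$ in Case (II).

\emph{Claim.} For each $n$ there are $m(n)$ and $\dt_n>0$ with the following property. If $w\in M$ is a unitary with $\|[w,\psi(a)]\|_2<\dt_n$ on $F_{m(n)}$, and $\eta>0$, then there is a $4\pi$-Lipschitz path $(w_s)_{0\le s\le1}$ in $\mathcal U$ with $w_0=1$, $\|w_1-w\|_2<\eta$, and $\|[w_s,\psi(a)]\|_2\le2^{-n}$ on $F_n$.

If not, there are counterexamples $(w^{(j)},\eta_j)$ with $w=(w^{(j)})\in\psi(A)'\cap N$. Write $w=e^{iH}$ by Corollary \ref{log}, and lift $H$ to self-adjoint $H_j$ of norm at most $2\pi$, chosen in $B$ in Case (I). Then $v_j=e^{-iH_j}w^{(j)}$ tends to $1$ in $\|\cdot\|_2$ along $\omega$. For each fixed $j$, apply Corollary \ref{log} with $A=\C$ to the constant sequence $v_j$. This gives $H_j'$ of the same kind as $H_j$, with $\|e^{iH_j'}-v_j\|_2<\eta_j$ and $\|H_j'\|_2^2\le25\|v_j-1\|_2+1/j$. By \eqref{lip}, the path $e^{isH_j}e^{isH_j'}$ works for $\omega$-most $j$. This contradiction proves the claim.

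We may assume that $m(n)\ge n$ increases and $\dt_n\le2^{-n}$ decreases. Call $v\in\mathcal U$ \emph{$n$-good} if $\|v\phi(a)v^*-\psi(a)\|_2<\dt_n/2$ on $F_{m(n)}$. By Lemma \ref{LN}(2), Theorem \ref{trace} and Corollary \ref{log} (with $A=\C$), there are $n$-good unitaries for every $n$. Let $v$ be $n$-good and $v'$ be $(n+1)$-good, and apply the claim to $w=v'v^*$. For small $\eta$, the path $w_sv$ ends at an $(n+1)$-good unitary, and along it the error on $F_n$ is at most $2^{1-n}$.

Concatenate such paths, spending $n$ units of time on the $n$-th. The speed there is at most $4\pi/n$, and $\sum_nn4^{1-n}<\infty$.
\end{proof}

\section{Absorption in the multiplier algebra}

In this section and the next, $A$ is unital, separable and amenable, and $\phi,\psi:A\to M$ are unital homomorphisms. They are essential in Case (I) and injective in Case (II).

An element of $M(B)$ of small trace may be the identity modulo $B$. So we first reserve some room in the corona algebra.

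\begin{lem}\label{corona}
In Case {\rm (I)}, after conjugating $\phi$ by a unitary of $M$, there is a projection $q\in C(B)$ which commutes with $\pi\phi(A)$ and $\pi\psi(A)$ and satisfies $q\,\pi\phi=q\,\pi\psi$. Moreover, there are mutually orthogonal projections $q_1,q_2,\ldots\le q$ commuting with $\pi\psi(A)$ such that each $q_i\,\pi\psi$ is injective.
\end{lem}

\begin{proof}
We use Cuntz's results on purely infinite simple algebras \cite{Cu}. Choose a projection $e\ne0,1$ in $C(B)$ with $[e]=0$, and an isometry $S$ with $SS^*=1-e$. By \cite{KP} there is a unital embedding of $A\otimes\mathcal O_\infty$ into $eC(B)e$ which factors through $\mathcal O_2$. Its restriction $\theta$ to $A$ has zero $KK$-class. Unital embeddings $A\to C(B)$ with the same $KK$-class are conjugate by a unitary of $C(B)$ \cite[Theorem 4.5]{GLN}. So there are unitaries $w_1,w_2$ with
$$\Ad w_1\circ\pi\phi=S\pi\phi(\cdot)S^*+\theta,\qquad\Ad w_2\circ\pi\psi=S\pi\psi(\cdot)S^*+\theta.$$
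Choose a unitary $y\in(1-e)C(B)(1-e)$ such that $w_2^*(y+e)w_1$ has zero $K_1$-class. This unitary lifts to a unitary of $M$, by which we conjugate $\phi$. Put $q=w_2^*ew_2$, and obtain the $q_i$ in the same way from orthogonal non-zero projections in $\mathcal O_\infty$.
\end{proof}

\begin{df}
In Case (I), fix $q$ and $q_i$ as above. Call $g\in M_+$ \emph{negligible} if $\pi(g)q_i=0$ for all but finitely many $i$. Negligible elements form a hereditary cone which is stable under $g\mapsto\psi(a)g\psi(a)^*$. In Case (II), every positive element is negligible.

Put $\MM=M(B\otimes\K)$ in Case (I) and $\MM=M\bar\otimes B(\ell^2)$ in Case (II), with matrix indices $0,1,2,\ldots$. Identify $M$ with the upper left corner $p_0\MM p_0$, and $\ell^\infty(M)$ with the diagonal. For $x=(x_k)\in\ell^\infty(M)$ put
$$\rk(x)=\sum_k\sup_{\tau\in X}d_\tau(x_k^*x_k).$$
This is subadditive, $\rk(x^*)=\rk(x)$, and $\rk(yxz)\le\rk(x)$ for $y,z\in\ell^\infty(M)$.
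\end{df}

The next lemma is where infinite sums in $M$ enter.

\begin{lem}\label{sum}
Let $f\in\ell^\infty(M)$ be a positive contraction. Let $b\in M_+$, with $b\notin B$ in Case {\rm (I)}, and suppose $\rk(f)<\inf_Xd_\tau(b)$. For every $\ep>0$ there is $s\in p_0\MM$ with $s^*s=(f^2-\ep)_+$ and $ss^*\in\Her(b)$.
\end{lem}

\begin{proof}
Choose constants $c_k>\sup_Xd_\tau(f_k)$ with $c=\sum c_k<\inf_Xd_\tau(b)$. By (F1) there are projections $P_k,P\in M\setminus B$ with constant traces $c_k,c$. By (F2) we may assume $P\in\Her(b)$, and there are $y_k\in P_kM$ with $y_k^*y_k=(f_k^2-\ep)_+$. By (F1) there is $v\in\MM$ with $v^*v=\diag(P_k)$ and $vv^*=P$. Put $s=v\diag(y_k)$.
\end{proof}

\begin{lem}\label{excise}
Let $\alpha$ be a pure state of $A$, $F\subset A$ a finite set, and $\ep>0$. There is $\dt>0$ with the following property. Let $f\in\ell^\infty(M)$ be a positive contraction with $\rk(f)<\dt$, and let $g$ be negligible with $\tau(g)<\dt$ on $X$. Then there is a contraction $s\in p_0\MM$ such that
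$$\|s^*\psi(a)s-\alpha(a)f^2\|<\ep\quad(a\in F),\qquad\|s^*gs\|<\ep,$$
$ss^*$ is negligible, and $\tau(ss^*)\le\rk(f)$ on $X$.
\end{lem}

\begin{proof}
By excision \cite{AAP}, choose $h\in A_+$ of norm one with $\|hah-\alpha(a)h^2\|<\ep/2$ on $F$. Let $0<\eta<1/3$ be small in terms of $F$ and $\ep$. Put
$$c=\min_{\tau\in X}\tau\big(\psi((h-1+\eta)_+)\big)>0,\qquad\dt=c\eta/4.$$
In Case (I), choose $i$ with $\pi(g)q_i=0$, and a positive lift $g'$ of $1-q_i$ with $\tau(g')<\dt$ on $X$. Such a lift is obtained by cutting any positive lift down by $1-e_n$. In Case (II) put $g'=0$. Let
$$y=1-\psi(h)+g+g',\qquad b=(3\eta-y)_+.$$
Write $\mu$ for the trace of a spectral projection in $\pi_\tau(M)''$. Weyl's inequality gives
$$\mu(y>2\eta)\le\mu(1-\psi(h)>\eta)+\mu(g+g'>\eta)\le1-c+2\dt/\eta.$$
So $d_\tau(b)\ge c/2>\dt$. In Case (I), $\pi(b)=q_i\,\pi\psi((h-1+3\eta)_+)\ne0$, so $b$ is negligible and $b\notin B$.

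Lemma \ref{sum} gives $s$ with $s^*s=(f^2-\eta)_+$ and $ss^*\in\Her(b)$. Then $ss^*$ is negligible and $\tau(ss^*)\le\rk(f)$. Also $s^*ys\le3\eta$, so $\|s^*gs\|\le3\eta$ and $\|s-\psi(h)s\|\le\sqrt{3\eta}$. Hence, up to errors which vanish with $\eta$, $s^*\psi(a)s$ equals $s^*\psi(hah)s$, and $\alpha(a)f^2$ equals $\alpha(a)s^*\psi(h^2)s$. These two differ by at most $\ep/2$.
\end{proof}

\begin{lem}\label{absorb}
For every finite $F\subset A$ and $\ep>0$ there are a finite $G\subset A$ and $\dt>0$ with the following property. Let $\rho:A\to\MM$ be a unital homomorphism. Let $f\in\ell^\infty(M)$ be a positive contraction with $\rk(f)<\dt$ and $\|[f,\rho(c)]\|<\dt$ for $c\in G$. Let $g$ be negligible with $\tau(g)<\dt$ on $X$. Then there is $V\in p_0\MM$ with $\|V\|\le2$ such that
$$\|V^*V-f^4\|<\ep,\qquad\|\psi(a)V-V\rho(a)\|<\ep\quad(a\in F),\qquad\|V^*gV\|<\ep,$$
$VV^*$ is negligible, and $\tau(VV^*)\le4\rk(f)$ on $X$.
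\end{lem}

\begin{proof}
Put $F'=\{1\}\cup F\cup F^*\cup\{a^*a:a\in F\}$, and let $\ep'>0$ be small in terms of $F$ and $\ep$. There are finitely many pure states $\alpha_l$, not necessarily distinct, and finitely many $b_{lj},c_{lj}\in A$ with
\begin{equation}\label{cpap}
\Big\|a-\sum_l\sum_{i,j}\alpha_l(b_{li}^*ab_{lj})\,c_{li}^*c_{lj}\Big\|<\ep'\qquad(a\in F').
\end{equation}
Indeed, approximate ${\rm id}_A$ by completely positive maps $A\to M_n\to A$. The second map is a finite sum of maps $[x_{ij}]\mapsto\sum x_{ij}c_i^*c_j$, as one sees from the square root of its Choi matrix. By the Krein--Milman and Kadison transitivity theorems, the first is a point-norm limit of finite sums of maps $a\mapsto[\alpha(b_i^*ab_j)]$ with $\alpha$ pure.

Let $F''$ consist of all $b_{li}^*ab_{l'j}$ with $a\in F'$, and let $G$ consist of $F'$ and all $c_{lj}$. Choose $s_1,s_2,\ldots$ successively by Lemma \ref{excise}, for $\alpha_l$, $F''$, a very small tolerance, and the negligible element
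$$g_l=\sum_j\psi(b_{lj})^*g\,\psi(b_{lj})+\sum_{l'<l}\sum_{x\in F''}\psi(x)s_{l'}s_{l'}^*\psi(x)^*.$$
This is possible for small $\dt$, since $\tau(g_l)$ is at most $\dt$ times a constant depending only on the data in \eqref{cpap} and on $F'$. For $x\in F''$, the element $s_l^*\psi(x)s_{l'}$ is then as close as we wish to $\alpha_l(x)f^2$ if $l=l'$, and to $0$ otherwise. Also $g^{1/2}\psi(b_{lj})s_l$ is as small as we wish.

Put $V_0=\sum_{l,j}\psi(b_{lj})s_l\rho(c_{lj})$ and $V=V_0f$. For small $\dt$, \eqref{cpap} gives
$$\|V_0^*\psi(a)V_0-f\rho(a)f\|<2\ep'\qquad(a\in F').$$
Taking $a=1$ gives $\|V_0\|\le2$ and the estimate for $V^*V$. Expanding $(\psi(a)V-V\rho(a))^*(\psi(a)V-V\rho(a))$, and using that $f$ almost commutes with $\rho(F')$, gives the intertwining estimate. The estimate for $V^*gV$ follows from the previous paragraph. Finally, $\tau(VV^*)\le4\sum_k\tau(f_k^2)\le4\rk(f)$, and $VV^*$ is dominated by a multiple of the negligible element $\sum\psi(b_{lj})s_ls_l^*\psi(b_{lj})^*$.
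\end{proof}

\section{A Voiculescu--Weyl--von Neumann theorem}

\begin{thm}\label{asym}
Let $\phi,\psi$ be as in Section 4, and suppose that they agree on $X$. Then there is a norm continuous path of unitaries $U_t\in M$ with $\|U_t\phi(a)U_t^*-\psi(a)\|\to0$ for all $a\in A$.
\end{thm}

\begin{proof}
Apply Lemma \ref{corona}, and then take $\phi_t$ from Proposition \ref{path}. In Case (I), $\pi\phi_t=\pi\phi$. So $\phi_t$ and $\psi$ take values in $M_q=\{x\in M:[\pi(x),q]=0\}$, and $\pi(\phi_t(a)-\psi(a))q=0$. In Case (II) put $M_q=M$. We compute in
$$\mathcal Q=C_b([0,\infty),\MM)/C_0([0,\infty),\MM),$$
and write $\phi_\bullet(a)$ for the class of the path $\phi_t(a)$ in the upper left corner.

\medskip\noindent\emph{Step 1: local units.}
Let $\mathcal D=C_b([0,\infty),\ell^\infty(M_q))$. Let $\mathcal J$ be the set of $x\in\mathcal D$ such that $\rk(x_t)\to0$ and $\pi(x_{t,k})q=0$ for all $t,k$. This is a self-adjoint ideal, not necessarily closed. We claim:
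\begin{quote}
$(*)$ For separable sets $\mathcal S\subset\mathcal D$ and $\mathcal T\subset\overline{\mathcal J}$ there is a positive contraction $e\in\mathcal J$ such that, in $\mathcal Q$, $e$ commutes with $\mathcal S$ and $ex=x$ for $x\in\mathcal T$.
\end{quote}
By \cite{Arv} there are positive contractions $e^{(n)}\in\mathcal J$ with $\|[e^{(n)},x]\|\to0$ on $\mathcal S$ and $\|e^{(n)}x-x\|\to0$ on $\mathcal T$. Choose $T_n\uparrow\infty$ such that $\rk(e^{(n)}_t)+\rk(e_t^{(n+1)})<1/n$ for $t\ge T_n$. Interpolating linearly from $e^{(n)}$ to $e^{(n+1)}$ on $[T_n,T_{n+1}]$ proves $(*)$.

The path $t\mapsto(\phi_{t+k}(a))_k$ lies in $\mathcal D$, because $(u_t)$ is Lipschitz. The path $x_t=(\phi_{t+k}(a)-\psi(a))_k$ lies in $\overline{\mathcal J}$. Indeed, for $a$ as in Proposition \ref{path}, the element ${\rm sign}(x)(|x|-\ep)_+$ is within $\ep$ of $x$, and its rank at time $t$ is at most $\ep^{-2}\sum_k\|x_{t,k}\|_2^2\to0$.

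So $(*)$ gives a positive contraction $e=(e_k)_k\in\mathcal J$ such that, as $t\to\infty$ and uniformly in $k$, $e_{t,k}$ asymptotically commutes with $\phi_{t+k}(a)$ and $\psi(a)$, and asymptotically acts as a unit on their difference.

\medskip\noindent\emph{Step 2: the swindle.}
Define homomorphisms $\rho,\rho':A\to\mathcal Q$ by
\begin{align*}
\rho_t&=\diag(\phi_t,\ \psi,\ \phi_{t+1},\ \psi,\ \phi_{t+2},\ldots),\\
\rho'_t&=\diag(\psi,\ \psi,\ \phi_{t+1},\ \psi,\ \phi_{t+2},\ldots).
\end{align*}
For a positive contraction $h$ put
$$R(h)=\begin{pmatrix}\cos(\pi h/2)&-\sin(\pi h/2)\\ \sin(\pi h/2)&\cos(\pi h/2)\end{pmatrix}.$$
If $h$ commutes with $x$ and $y$, and $h(x-y)=x-y$, then $R(h)(x\oplus y)R(h)^*=y\oplus x$. Put
$$W_1=R(e_0)\oplus R(e_1)\oplus\cdots,\qquad W_2=1\oplus R(e_0)\oplus R(e_1)\oplus\cdots,\qquad W=W_2W_1.$$
In $\mathcal Q$, conjugation by $W_1$ takes $\rho$ to $\diag(\psi,\phi_t,\psi,\phi_{t+1},\ldots)$. Conjugation by $W_2$ takes this to $\diag(\psi,\psi,\phi_t,\psi,\phi_{t+1},\ldots)$. Since $\sup_k\|u_{t+k+1}-u_{t+k}\|\to0$, the last map is $\rho'$. Thus
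\begin{equation}\label{W}
W\rho(a)=\rho'(a)W\qquad(a\in A).
\end{equation}

Apply $(*)$ again, with $\mathcal S=\rho(A)\cup\rho'(A)$ and with $\mathcal T$ consisting of $(e_0,e_0,e_1,e_1,\ldots)$ and $(0,e_0,e_0,e_1,e_1,\ldots)$. We get a positive contraction $f\in\mathcal J$ which, in $\mathcal Q$, commutes with $\rho(A)$ and $\rho'(A)$, and acts as a two-sided unit on $W-1$ and on $\rho(a)-\rho'(a)=\phi_\bullet(a)-\psi(a)$. Write $f=f_0+f'$, where $f_0=p_0f$.

\medskip\noindent\emph{Step 3: absorbing the extra summands.}
We construct $V\in p_0\mathcal Q$ with
\begin{equation}\label{V}
V^*V=f'^4,\qquad\psi(a)V=V\rho(a),\qquad f_0V=0.
\end{equation}
Let $F_n\subset A$ be increasing finite sets with dense union, and let $(G_n,\dt_n)$ be given by Lemma \ref{absorb} for $(F_n,1/n)$. Choose $T_n\uparrow\infty$ such that, for $t\ge T_n-1$,
$$\rk(f_t)<\dt_n/5,\qquad\|[f'_t,\rho_t(c)]\|<\dt_n\quad(c\in G_n).$$
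Choose $T_1=t_0<t_1<\cdots\to\infty$, with gaps at most $1$, such that both the gaps and the oscillation of $f$ on $[t_j,t_{j+1}]$ tend to $0$.

Put $V_{-1}=0$. For $t_j\in[T_n,T_{n+1})$, obtain $V_j$ from Lemma \ref{absorb} for $(F_n,1/n)$, applied to $\rho_{t_j}$, $f'_{t_j}$ and
$$g=f_{t_j,0}+V_{j-1}V_{j-1}^*.$$
This $g$ is negligible, and $\tau(g)\le\rk(f_{t_j})+4\rk(f_{t_{j-1}})<\dt_n$. The estimate for $V_j^*gV_j$ gives $\|f_{t_j,0}V_j\|\to0$ and $\|V_{j-1}^*V_j\|\to0$. On $[t_j,t_{j+1}]$ put $V_t=\cos\theta\,V_j+\sin\theta\,V_{j+1}$, where $\theta$ runs linearly from $0$ to $\pi/2$. This path satisfies \eqref{V}.

\medskip\noindent\emph{Step 4: the unitary.}
By \eqref{V}, $Vp_0=0$, so $V\rho(a)=V\rho'(a)$. Also $\phi_\bullet(a)V=\psi(a)V$, since $f_0V=0$. Hence $Z=f_0^2+V\in p_0\mathcal Q$ satisfies
$$Z^*Z=f^4,\qquad\phi_\bullet(a)Z=Z\rho(a),\qquad\psi(a)Z=Z\rho'(a).$$
As $Z^*Z$ acts as a unit on $W-1$, the element $U=p_0+Z(W-1)Z^*$ is a unitary of $p_0\mathcal Qp_0=C_b([0,\infty),M)/C_0([0,\infty),M)$. By \eqref{W},
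\begin{align*}
U\phi_\bullet(a)-\psi(a)U&=\phi_\bullet(a)-\psi(a)+Z\big((W-1)\rho(a)-\rho'(a)(W-1)\big)Z^*\\
&=\phi_\bullet(a)-\psi(a)-Z\big(\rho(a)-\rho'(a)\big)Z^*\\
&=\phi_\bullet(a)-\psi(a)-f_0^2\big(\phi_\bullet(a)-\psi(a)\big)f_0^2=0.
\end{align*}
By polar decomposition, $U$ has a representative which is unitary for all large $t$. Multiply it by $u_t$ and shift the parameter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose $\tau\circ\phi=\tau\circ\psi$. After adjoining a unit to $A$, the maps are unital. They have the same kernel because $\tau$ is faithful. Pass to the quotient, which is amenable, and apply Theorem \ref{asym}. The converse is clear.
\end{proof}

To make the errors lie in $B$ we patch along an approximate identity, as in \cite{MT,PW}.

\begin{proof}[Proof of Theorem \ref{A}]
Clearly (2) implies (1). Assume (1), and take $U_t$ from Theorem \ref{asym}. Choose $0=t_1<t_2<\cdots\to\infty$ such that the oscillation of $U$ on $[t_j,t_{j+1}]$ tends to $0$. Let $F_j\subset A$ be increasing finite sets with dense union. Choose an approximate identity $(b_j)$ of $B$ with $b_0=0$ and $b_{j+1}b_j=b_j$, so quasicentral that $b_j^{1/2}$ and $d_j=(b_j-b_{j-1})^{1/2}$ commute up to $2^{-j}$ with $\phi(F_j)$, $\psi(F_j)$ and all $U_s$ with $s\le t_{j+1}$. For $t\in[t_n,t_{n+1}]$ put
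$$y_t=U_tb_n+\sum_{j>n}U_{t_j}d_j^2=\sum_{j\ge n}x_jc_j^2,$$
where $(x_n,c_n)=(U_t,b_n^{1/2})$ and $(x_j,c_j)=(U_{t_j},d_j)$ for $j>n$. The series differs from $\sum c_jx_jc_j$ by a norm convergent series in $B$, so it converges strictly. The path $y_t$ is norm continuous.

We have $\sum c_j^2=1$, and $c_ic_j=0$ for $|i-j|>1$. Let $a\in\bigcup F_j$. Up to elements of $B$ whose norms tend to $0$ as $t\to\infty$,
\begin{align*}
y_t\phi(a)-\psi(a)y_t&=\sum_jc_j\big(x_j\phi(a)-\psi(a)x_j\big)c_j,\\
y_t^*y_t-1&=\sum_{|i-j|=1}c_i^2(x_i^*x_j-1)c_j^2,
\end{align*}
and similarly for $y_ty_t^*-1$. Each sum on the right, and each of its tails, has norm at most twice the supremum of the norms of its bracketed terms. Those terms tend to zero. So the sums lie in $B$, and tend to $0$ as $t\to\infty$.

Thus for large $t$ the element $y_t$ is invertible, and the unitary $u_t=y_t|y_t|^{-1}$ satisfies $u_t-y_t\in B$ and $\|u_t-y_t\|\to0$. After a shift of the parameter, (2) holds on a dense subset of $A$, hence on $A$.
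\end{proof}

\begin{rem}
Theorem \ref{A} also holds for any separable amenable $A$ when $\pi\phi$ and $\pi\psi$ are both injective and non-unital. Apply it to the forced unitizations, which are essential.
\end{rem}

\section{Liftable extensions with prescribed traces}

The existence theorem of \cite{CGSTW} requires the UCT for the domain. We apply it to the unitized cone over $A$, which always satisfies the UCT, and recover $A$ inside the multiplier algebra of the cone.

\begin{thm}\label{exist}
Let $A$ be a unital separable amenable \CA, let $B$ satisfy {\rm (S)}, and let $\gamma:T(B)\to T_f(A)$ be continuous and affine. There is a unital essential homomorphism $\phi:A\to M(B)$ with $\tau\circ\phi=\gamma(\tau)$ for all $\tau\in T(B)$.
\end{thm}

\begin{proof}
By \cite[Remark 6.5]{GLN}, $M(B)$ contains unitally a simple AF-algebra $F$, which may be taken infinite dimensional, such that restriction identifies $T(B)$ with $T(F)$. Let $D=\{x\in C([0,1],A):x(0)\in\C1\}$. This algebra is amenable and homotopy equivalent to $\C$. So it satisfies the UCT, $K_0(D)=\mathbb Z[1]$ and $K_1(D)=0$. The traces
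$$\tilde\gamma(\tau)(x)=\int_0^1\gamma(\tau)(x(t))\,dt$$
are faithful, and with $[1]\mapsto[1]$ they define a morphism from the Elliott invariant of $D$ to that of $F$. By \cite[Corollary C]{CGSTW}, any such morphism which is faithful on traces, from a unital separable amenable UCT algebra to a unital separable simple amenable $\mathcal Z$-stable one, is induced by a unital embedding. We obtain an embedding $\Phi:D\to F\subset M(B)$ with $\tau\circ\Phi=\tilde\gamma(\tau)$.

Let $h$ be the image of the function $t\mapsto t1$, and let $E=\overline{hB}$, a Hilbert $B$-module. The cone $C_0((0,1],A)$ acts on $E$ faithfully and non-degenerately. The action extends to its multiplier algebra, and the constant functions give a unital homomorphism $\lambda:A\to L(E)$. Put $g_n(t)=\min(1,(nt-1)_+)$. If $k\in L(E)$ is compact, then $\|k(1-g_n(h))\|\to0$. But $\|\lambda(a)(1-g_n(h))\|=\|a\|$ for every $n$, by faithfulness. So $\lambda(a)$ is compact only for $a=0$.

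Let $b\in B$ be strictly positive and put $c=hbh$. Then $E=\overline{cB}$ and $d_\tau(c)=d_\tau(h)=1=d_\tau(b)$. Neither $B$ nor $\overline{cBc}\cong K(E)$ is unital, so $0$ is an accumulation point of the spectra of $b$ and $c$. Hence $d_\tau((c-\ep)_+)<d_\tau(b)$ and $d_\tau((b-\ep)_+)<d_\tau(c)$ for all $\tau$ and $\ep>0$. By strict comparison, $b$ and $c$ are Cuntz equivalent. Since $B$ has stable rank one, there is a Hilbert module unitary $v:B\to E$ \cite{CEI}. Put $\phi(a)=v^*\lambda(a)v\in L(B)=M(B)$. This map is unital and essential.

In $B^{**}$, $v$ is a partial isometry from $1$ to the support of $h$. Extending $\tau$ normally to $B^{**}$, we get
\[
\tau(\phi(a))=\lim_n\tau\big(v^*\Phi(g_n\otimes a)v\big)=\lim_n\tau\big(\Phi(g_n\otimes a)\big)=\gamma(\tau)(a).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Each $\tau\in T(B)$ is faithful on $M(B)$, so an essential $\phi$ does give a continuous affine map into $T_f(A)$. Injectivity is Theorem \ref{A}, and surjectivity is Theorem \ref{exist}.
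\end{proof}

\begin{cor}
Let $A$ be a unital separable amenable \CA\ and let $B$ satisfy {\rm (S)}. There is a unital essential extension of $A$ by $B$ with a unital lift if and only if $A$ has a faithful tracial state. Two such extensions are strongly unitarily equivalent whenever they have unital lifts which agree on $T(B)$.
\end{cor}

\begin{proof}
Apply Theorem \ref{B}, with a constant $\gamma$ for the existence statement.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AAP} C.~A. Akemann, J. Anderson and G.~K. Pedersen, \emph{Excising states of $C^*$-algebras}, Canad. J. Math. 38 (1986).
\bibitem{Arv} W. Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J. 44 (1977).
\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $*$-homomorphisms I: Unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.
\bibitem{Con} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).
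\bibitem{CEI} K. Coward, G.~A. Elliott and C. Ivanescu, \emph{The Cuntz semigroup as an invariant for $C^*$-algebras}, J. Reine Angew. Math. 623 (2008).
\bibitem{Cu} J. Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. 113 (1981).
\bibitem{DE} M. Dadarlat and S. Eilers, \emph{On the classification of nuclear $C^*$-algebras}, Proc. London Math. Soc. 85 (2002).
\bibitem{EHSSTW} S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis and S. White, \emph{Regular simple nuclear $C^*$-algebras}, arXiv:2610.09390.
\bibitem{Fu} X. Fu, \emph{From stable rank one to real rank zero: a note on tracial approximate oscillation zero}, arXiv:2512.23911.
\bibitem{FL} X. Fu and H. Lin, \emph{Tracial oscillation zero and stable rank one}, arXiv:2112.14007.
\bibitem{GLN} J. Gabe, H. Lin and P.~W. Ng, \emph{Extensions of $C^*$-algebras}, arXiv:2307.15558.
\bibitem{Haa} U. Haagerup, \emph{A new proof of the equivalence of injectivity and hyperfiniteness for factors on a separable Hilbert space}, J. Funct. Anal. 62 (1985).
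\bibitem{HW} S. Hua and S. White, \emph{Uniqueness for embeddings of nuclear $C^*$-algebras into type II$_1$ factors}, arXiv:2601.08779.
\bibitem{KNZ} V. Kaftal, P.~W. Ng and S. Zhang, \emph{Strict comparison of positive elements in multiplier algebras}, Canad. J. Math. 69 (2017).
\bibitem{KP} E. Kirchberg and N.~C. Phillips, \emph{Embedding of exact $C^*$-algebras in the Cuntz algebra $\mathcal O_2$}, J. Reine Angew. Math. 525 (2000).
\bibitem{KR} E. Kirchberg and M. R\o rdam, \emph{Central sequence $C^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. 695 (2014).
\bibitem{Lin02} H. Lin, \emph{Stable approximate unitary equivalence of homomorphisms}, J. Operator Theory 47 (2002).
\bibitem{Linsr} H. Lin, \emph{Strict comparison and stable rank one}, J. Funct. Anal. (2025).
\bibitem{MT} V. Manuilov and K. Thomsen, \emph{The Connes--Higson construction is an isomorphism}, J. Funct. Anal. 213 (2004).
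\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\mathcal Z$-absorption of nuclear $C^*$-algebras}, Acta Math. 209 (2012).
\bibitem{OAI} OpenAI, \emph{Tracial projection methods and uniform property Gamma}, preprint, September 2026, github.com/openai/math.
\bibitem{PW} N.~C. Phillips and N. Weaver, \emph{The Calkin algebra has outer automorphisms}, Duke Math. J. 139 (2007).
\bibitem{Sch} C. Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. 192 (2020).
\bibitem{Th} H. Thiel, preprint, 2026, as described in the introduction of \cite{EHSSTW}.
\bibitem{Voi} D. Voiculescu, \emph{A non-commutative Weyl--von Neumann theorem}, Rev. Roumaine Math. Pures Appl. 21 (1976).
\bibitem{Zh} S. Zhang, \emph{A Riesz decomposition property and ideal structure of multiplier algebras}, J. Operator Theory 24 (1990).
\end{thebibliography}

\end{document}
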